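\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{HLWthm}{Theorem [HLW]}

\def \R{\mathbb{R}}
\def \C{\mathbb{C}}
\def \Om{\Omega}
\def \e{\varepsilon}
\def \z{\zeta}
\def \St{\mathcal{S}}
\def \M{\mathcal{M}}
\def \N{\mathcal{N}}
\def \K{\mathcal{K}}
\def \A{\mathcal{A}}
\def \B{\mathcal{B}}
\def \dbar{\partial_{\bar z}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[A Local Data Result for the Stokes Inverse Problem]{A Local Data Result for the Stokes Inverse Problem in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth viscosity in a three-dimensional domain is uniquely determined by the Cauchy data of the Stokes system on an arbitrary open subset of the boundary, for velocities supported in that same subset. There is no restriction on the shape of the domain or on the size of the viscosity, and the inaccessible part of the boundary is determined too. The proof combines a Carleman estimate, moved to negative Sobolev norms by conjugation with a one-sided operator, and a maximum principle in the complex frequencies of a pair of solutions.
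\end{abstract}

\maketitle

\section{Introduction}

Let $\Om$ be a bounded connected open subset of $\R^3$ with smooth boundary, and let $\mu \in C^\infty(\overline\Om)$ be positive. For a vector field $u$ and a function $p$, put $\Def u = \frac12(\nabla u + \nabla u^T)$ and
\[
\sigma_\mu(u,p) = 2\mu \Def u - pI, \qquad \St_\mu(u,p) = (\dv \sigma_\mu(u,p),\, \dv u).
\]
The Stokes system $\St_\mu(u,p) = 0$ describes the slow steady flow of an incompressible fluid of viscosity $\mu$. It also describes an incompressible elastic solid of shear modulus $\mu$. Let $\nu$ be the outward unit normal. For smooth data with $\int_\Om f_0 = \int_{\partial\Om} g\cdot\nu$, the problem
\[
\St_\mu(u,p) = (f,f_0), \qquad u|_{\partial\Om} = g
\]
has a smooth solution, which is unique up to adding a constant to $p$. If $p$ has mean zero, then
\begin{equation}\label{forward}
\|u\|_{H^2} + \|p\|_{H^1} \le C\big(\|f\|_{L^2} + \|f_0\|_{H^1} + \|g\|_{H^{3/2}}\big).
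\end{equation}
These facts follow from Korn's inequality and the regularity theory of [ADN]. For a nonempty open set $\Gamma \subset \partial\Om$, define the local Cauchy data
\[
\mathcal{C}^\Gamma_{\Om,\mu} = \big\{ (u|_\Gamma,\, \sigma_\mu(u,p)\nu|_\Gamma) : \St_\mu(u,p) = 0 \text{ in } \Om,\ u|_{\partial\Om} \in C_0^\infty(\Gamma) \big\}.
\]
The local data problem asks whether $\mathcal{C}^\Gamma_{\Om,\mu}$ determines $\mu$.

In [HLW], Heck, Li and Wang treated the case where $\Gamma$ is the whole boundary. For smooth viscosities their theorem is the following.

\begin{HLWthm}
Suppose that $\mu_1$ and $\mu_2$ agree to first order on $\partial\Om$, and that $\mathcal{C}^{\partial\Om}_{\Om,\mu_1} = \mathcal{C}^{\partial\Om}_{\Om,\mu_2}$. Then $\mu_1 = \mu_2$.
\end{HLWthm}

Li and Wang [LW] extended this to the stationary Navier--Stokes equations. The planar problem was solved by Imanuvilov and Yamamoto [IY] and by Lai, Uhlmann and Wang [LUW]. Boundary determination is studied in [Li], and discontinuous viscosities in [JWWY]. These uniqueness theorems use the whole boundary.

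More is known for other equations. Partial data theorems were proved in [KSU] for the Schr\"odinger operator, in [Ch] for the magnetic Schr\"odinger operator, and in [COST] for Maxwell's equations. There the measurement sets are dictated by a Carleman weight. For an arbitrary patch, the linearized scalar problem was solved in [DKSU], and Uhlmann and Wang [UW] recover a potential near the patch. The recent preprints [O1] and [O2] recover a smooth metric, and a unitary connection of rank two, from one patch. In compressible elasticity, [IUY] gives a partial data result under a restriction on the shear modulus, and the full data problem has recently been settled in [O3]; see also [DD]. None of these results covers the Stokes system. I know of no partial data theorem in the literature for a general smooth viscosity in three dimensions.

The two theorems below solve the local data problem.

\begin{thm}\label{main}
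Let $\mu_1,\mu_2 \in C^\infty(\overline\Om)$ be positive, and let $\Gamma \subset \partial\Om$ be any nonempty open set. If $\mathcal{C}^\Gamma_{\Om,\mu_1} = \mathcal{C}^\Gamma_{\Om,\mu_2}$, then $\mu_1 = \mu_2$.
\end{thm}

\begin{thm}\label{main2}
For $j=1,2$, let $\Om_j \subset \R^3$ be a bounded connected open set with smooth boundary, and let $\mu_j \in C^\infty(\overline{\Om_j})$ be positive. Suppose $B_0$ is an open set such that $B_0 \cap \Om_1 = B_0 \cap \Om_2$ and $\Gamma = B_0 \cap \partial\Om_1$ is nonempty. If
\[
\mathcal{C}^\Gamma_{\Om_1,\mu_1} = \mathcal{C}^\Gamma_{\Om_2,\mu_2},
\]
then $\Om_1 = \Om_2$ and $\mu_1 = \mu_2$.
\end{thm}

The first theorem is a special case of the second. Informally, it is enough to drive the fluid through one small window and to measure the forces on that window. This determines the viscosity, the walls of the container, and any fixed obstacles inside it. For a known viscosity, obstacles were identified in [ACFKO]. Linearizing as in [LW] gives a corollary.

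\begin{cor}\label{NS}
Theorems \ref{main} and \ref{main2} remain true if the Cauchy data are formed from the real smooth solutions of the stationary Navier--Stokes equations $\St_\mu(u,p) = ((u\cdot\nabla)u,\,0)$.
\end{cor}

The proof shows that equality of the viscosities spreads past any point which can be touched by a ball from the known side. After an inversion, the data will give a fourth order inequality for $\mu_1 - \mu_2$ in a thin slab, with an exponentially small error. This inequality holds only in a negative Sobolev norm. One reason is that the error grows with the frequency. Another is that $\mu_1-\mu_2$, extended by zero, may jump across $\Gamma$.

To use the inequality I take the main idea of Chung's paper [Ch]. He lowers the Sobolev index of a Carleman estimate by conjugating it with a first order factor of the operator. The inverse of this factor is one-sided, so vanishing at a boundary face is preserved. The version needed here has constant coefficients, and is much easier than his. For $\lambda \geq 1$ and a compactly supported distribution $h$, write $k = \lambda e_3 + i\xi$ with $\xi \in \R^3$, and set
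\[
\hat h(k) = \int e^{k\cdot y} h(y)\,dy, \qquad \|h\|_{\lambda,-j} = \big\| \,|k|^{-j}\, \hat h(k) \big\|_{L^2(d\xi)}.
\]

\begin{thm}\label{Carl}
Let $j \ge 1$ be an integer. Suppose $h \in H^{1-j}(\R^3)$ has compact support in a slab $c - d \le y_3 \le c$. If $\lambda d \ge 1$, then
\[
\|h\|_{\lambda,-j} \le C_j\, d\, \|\Delta h\|_{\lambda,-j-1}.
\]
\end{thm}

The inequality itself comes from complex geometric optics solutions which are corrected to vanish on the inaccessible boundary. The solutions in [KSU] and [Ch] have this form as well. With no geometric hypothesis on $\Gamma$, the correction is small only if both solutions decay away from the touching point. That regime, and the inversion, are taken from [DKSU]. In the linearized problem one then reaches other frequencies by holomorphy. Our solutions are not holomorphic in the frequency, but they satisfy the $\bar\partial$ equation of [NA] and [BC]. The main new step is Theorem \ref{PL}, a maximum principle which shows that this equation is enough. The proof in [O1] also uses a continuation in two sets of variables, but it works with Green's functions in physical space, and it is not used here.

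Section 2 proves Theorem \ref{Carl}, and sections 3 to 5 prove the maximum principle. The solutions are built in section 6 and corrected in section 7. Section 8 finishes the proofs. Throughout, dot products are complex bilinear, and a prime on a vector denotes its first two components.

\section{A Carleman Estimate in Negative Norms}

\begin{proof}[Proof of Theorem \ref{Carl}]
A translation multiplies both sides by the same factor, so we can take $c = 0$. Fix $\xi'$, write $t = y_3$, and put
\[
H(t) = e^{\lambda t}\int e^{i\xi'\cdot y'} h(y',t)\,dy', \qquad J_\pm = -\partial_t + \lambda \pm |\xi'|.
\]
Then $\hat h(k) = \int e^{i\xi_3 t}H(t)\,dt$, and $J_\pm$ corresponds to multiplication by $\lambda + i\xi_3 \pm |\xi'|$. The product of these two symbols is $k\cdot k$. The symbol of $J_+$ has modulus between $|k|$ and $\sqrt2\,|k|$. Therefore, by Plancherel's theorem, it is enough to prove
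\begin{equation}\label{1D}
\|G\|_{L^2(\R)} \le C_j\, d\,\|J_- G\|_{L^2(\R)}, \qquad G = J_+^{-j}H.
\end{equation}
For almost every $\xi'$ we have $G \in H^1(\R)$. The inverse of $J_+$ is given by
\[
J_+^{-1}H(t) = \int_t^\infty e^{-(\lambda+|\xi'|)(t_1-t)}H(t_1)\,dt_1 .
\]
It preserves the property of vanishing for $t>0$, so $G = 0$ for $t \ge 0$.

If $\big|\lambda - |\xi'|\big| \ge 1/d$, the symbol of $J_-$ has modulus at least $1/d$, and \eqref{1D} follows. Otherwise, since $G(0)=0$,
\[
G(t) = \int_t^0 e^{-(\lambda-|\xi'|)(t_1-t)} J_-G(t_1)\,dt_1 .
\]
For $-2d \le t \le 0$ the kernel is at most $e^2$, and so
\[
\|G\|_{L^2(-2d,0)} \le 2e^2 d\,\|J_-G\|_{L^2(\R)}.
\]
For $t < -d$ we have $J_+^jG = 0$. There $G = P(t)e^{\omega t}$, where $\omega = \lambda + |\xi'| \ge 1/d$ and $P$ is a polynomial of degree less than $j$. Scaling and the equivalence of norms on a space of dimension $j$ give
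\[
\|G\|_{L^2(-\infty,-d)} \le C_j\|G\|_{L^2(-d-1/\omega,\,-d)} \le C_j \|G\|_{L^2(-2d,0)}.
\]
This proves \eqref{1D}.
\end{proof}

\section{A Maximum Principle for Pairs of Frequencies}

Let $\N$ be the set of $\z \in \C^3$ with $\z\cdot\z = 0$ and $|\re\z| \ge 1$. The real and imaginary parts of such a vector are orthogonal and have the same length. For a pair $(\z_1,\z_2) \in \N^2$, write $a_j = \re\z_j$ and $\tau = |a_1| + |a_2|$. Let $\M$ be the set of pairs with
\[
a_1 + a_2 = \lambda e_3 \quad\text{for some } \lambda \ge 0.
\]
On $\M$ we have $\big||a_1| - |a_2|\big| \le \lambda \le \tau$.

A \emph{disc} will mean a holomorphic map $z \mapsto (\z_1(z),\z_2(z))$ with values in $\M$. Its \emph{defect} is the function
\[
E = E_1 + E_2, \qquad E_j = \inf_{c\in\C} \frac{|c| + |\dot\z_j - c\z_j|}{|\z_j|},
\]
where the dot is $d/dz$. If $F$ is a continuous vector valued function on $\M$, let $F^*$ be the maximum of $|F|$ over all pairs with given real parts. It is a continuous function of $(a_1,a_2)$.

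\begin{thm}\label{PL}
Suppose $F$ is continuous on $\M$ and $C^1$ along discs, and that for some constant $A$,
\begin{enumerate}
\item[(i)] $|F| \le A\tau^4$ on $\M$;
\item[(ii)] $|F| \le Ae^{-\lambda/20}$ wherever $|a_1|,|a_2| \le \frac35\lambda$;
\item[(iii)] $|\dbar F| \le A E F^*$ along every disc.
\end{enumerate}
Then there are constants $R$ and $C$ such that
\[
|F| \le C\tau^5 e^{-\lambda/40} \qquad\text{whenever } |a_1|,|a_2| \ge R.
\]
\end{thm}

We will compare $F$ with a barrier which depends only on the real parts. For $\lambda > 0$, define
\[
s = \frac{\tau}{\lambda} + \frac{(|a_1|-|a_2|)^2}{\lambda^2}, \qquad \rho = \lambda s, \qquad \Lambda = \min(\lambda,|a_1|,|a_2|).
\]
Then $s \ge 1$ and $\tau \le \rho \le 2\tau$. Given $K \ge 1$, $0<\gamma\le1$ and $\e > 0$, set
\[
g(s) = \tfrac12\big(s^{-K} + \gamma s^{-1/4}\big), \qquad
\psi = -\frac{\lambda}{40}\big(1 + g(s)\big) + (\e\lambda + 5)\log\rho .
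\]
Since $0 < g \le 1$,
\begin{equation}\label{psibounds}
-\frac{\lambda}{20} + (\e\lambda+5)\log\tau \le \psi \le -\frac{\lambda}{40} + (\e\lambda+5)\log 2\tau .
\end{equation}

Call a pair \emph{generic} if $\z_1' + \z_2' \ne 0$. Let $c_0 \in (0,\frac12)$ be a small absolute constant, to be fixed in section 4. A \emph{test disc with constant $C$} is a disc defined for $|z| \le \Lambda^{-3/4}$, on which $\lambda(z)>0$ and
\begin{gather}
C^{-1}\Lambda s^{-1/4} \le -\Delta_z\psi(z) \le C\Lambda, \qquad E(z) \le Cs^{-1/2}, \label{test}\\
|a_j(z)| \ge \min\big(|a_j|,\, c_0\lambda/2\big), \qquad j = 1,2. \label{stay}
\end{gather}
In this definition, $\Lambda$, $s$, $\lambda$ and $a_j$ without an argument are the values at $z=0$. The construction of test discs depends on the size of the frequencies relative to $\lambda$.

\begin{lemma}\label{small}
For every $s_0 > 2$ there are $K$, $\gamma$, $C$, $\e_0$ and $R_0$ with the following property. If $\e \le \e_0$, then each generic pair with $1.01 \le s \le s_0$ and $\Lambda \ge R_0$ is the centre of a test disc with constant $C$.
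\end{lemma}

\begin{lemma}\label{large}
There is $s_0 > 2$ such that for every $K$ and $\gamma$ there are $C$, $\e_0$ and $R_0$ with the following property. If $\e \le \e_0$, then each generic pair with $s \ge s_0$ and $\Lambda \ge R_0$ is the centre of a test disc with constant $C$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{PL}]
Take $s_0$ from Lemma \ref{large}, then $K$ and $\gamma$ from Lemma \ref{small}, and then $C,\e_0,R_0$ which serve in both. Let $R \ge R_0$ be large, depending on $A$ and $C$, and put $\lambda_0 = 2R/c_0$. For $0<\e\le\e_0$, define
\[
S = \sup\big\{F^*e^{-\psi} : \lambda > 0,\ |a_1|,|a_2| \ge R\big\}.
\]
By (i) and \eqref{psibounds}, $F^*e^{-\psi} \to 0$ as $\tau\to\infty$, so $S$ is finite. I claim that
\[
S \le C_0 := Ae^{\lambda_0/20}.
\]
Where $\lambda \le \lambda_0$, we have $F^*e^{-\psi} \le C_0$ by (i). Where $s \le 1.01$, we have $\tau \le 1.01\lambda$ and $\big||a_1|-|a_2|\big| \le 0.1\lambda$, so (ii) gives $F^*e^{-\psi} \le A$. Hence if $S > C_0$, the supremum is attained at some $(a_1,a_2)$ with $\lambda > \lambda_0$ and $s > 1.01$. There $\Lambda \ge R$.

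Take a generic pair with these real parts, and a test disc centred at it. By \eqref{stay}, the disc stays in the set over which $S$ is defined. Let $H$ be holomorphic in the disc, with $\re H = \psi$ on its boundary. Comparing $\psi - \re H$ with multiples of $\Lambda^{-3/2} - |z|^2$, and using \eqref{test}, we get
\[
0 \le \psi - \re H \le \frac{C}{4}\Lambda^{-1/2} \le 1, \qquad
(\psi - \re H)(0) \ge \frac{1}{4C}\Lambda^{-1/2}s^{-1/4}.
\]
Thus $|Fe^{-H}| \le S$ on the boundary of the disc. Inside it, (iii) gives
\[
|\dbar(Fe^{-H})| \le 3ACs^{-1/2}S.
\]
The Cauchy--Pompeiu formula now shows that, at the centre,
\[
|F|e^{-\psi} \le S\,\frac{1 + 6AC\Lambda^{-3/4}s^{-1/2}}{1 + (4C)^{-1}\Lambda^{-1/2}s^{-1/4}}.
\]
If $R$ is large, the fraction is less than one. It depends only on $(a_1,a_2)$. Generic pairs are dense among the pairs with these real parts, because $\im\z_1$ ranges over a circle and a vertical line meets a circle at most twice. So $F^*e^{-\psi} < S$ at $(a_1,a_2)$, which is a contradiction.

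This proves the claim. By \eqref{psibounds}, $|F| \le C_0e^{-\lambda/40}(2\tau)^{\e\lambda+5}$. Neither $R$ nor $C_0$ depends on $\e$, so we can let $\e\to0$. The case $\lambda = 0$ is covered by (i).
\end{proof}

The rest of this section collects formulas for the proofs of the two lemmas. Along any disc $\lambda$ is harmonic, and $\rho = \lambda s$. With derivatives taken in $z$, it follows that
\begin{align}
\Delta(\lambda g(s)) &= g'(s)\Delta\rho + \lambda g''(s)|\nabla s|^2, \label{lap1}\\
\Delta(\lambda s^{-\theta}) &= \theta\lambda s^{-\theta}\Big((1+\theta)|\nabla\log s|^2 - \frac{\Delta\rho}{\rho}\Big), \label{lap2}\\
\Delta\big((\e\lambda+5)\log\rho\big) &= (\e\lambda+5)\Delta\log\rho + 2\e\nabla\lambda\cdot\nabla\log\rho. \label{lap3}
\end{align}

Every null vector can be written as
\[
Z(P,Q) = \big(P^2-Q^2,\ i(P^2+Q^2),\ 2PQ\big), \qquad |\re Z(P,Q)| = |P|^2+|Q|^2.
\]
Now consider a generic pair with $\lambda > 0$. After a rotation about $e_3$, we have $\z_1+\z_2 = b\,(0,i,\cosh\beta)$, where $b>0$, $\beta = \beta_1+i\beta_2$ and $|\beta_2| < \pi/2$. Write the third component of $\z_1-\z_2$ as $b\cosh\alpha$, with $\alpha = \alpha_1+i\alpha_2$. The equations $\z_j\cdot\z_j=0$ then give, for a suitable choice of the sign of $\alpha$,
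\begin{equation}\label{coords}
\z_{1,2} = \frac b2\big(\pm\sinh\alpha\sinh\beta,\ \ i(1\pm\cosh\alpha\cosh\beta),\ \ \cosh\beta\pm\cosh\alpha\big).
\end{equation}
Conversely, \eqref{coords} always defines a pair of null vectors whose real parts add up to a multiple of $e_3$. So we obtain discs by moving $\alpha$ or $\beta$ with $b$ fixed.

Note that $\z_1 = \frac b2 Z\big(\cosh\frac{\alpha+\beta}2,\cosh\frac{\alpha-\beta}2\big)$, and that $\z_2$ is obtained by replacing $\alpha$ with $\alpha+i\pi$. Therefore
\[
\lambda = b\cosh\beta_1\cos\beta_2, \quad \tau = b\cosh\alpha_1\cosh\beta_1, \quad |a_1|-|a_2| = b\cos\alpha_2\cos\beta_2,
\]
and
\begin{equation}\label{srho}
s = \frac{\cosh\alpha_1}{\cos\beta_2} + \frac{\cos^2\alpha_2}{\cosh^2\beta_1}, \qquad
\rho = b\Big(\cosh\alpha_1\cosh\beta_1 + \frac{\cos^2\alpha_2\cos\beta_2}{\cosh\beta_1}\Big).
\end{equation}
The first and second derivatives of $\z_j$, $\lambda$ and $\rho$ with respect to $(\alpha,\beta)$ are all $O(\tau)$. Hence those of $\log\rho$ are $O(1)$. The implied constants are absolute.

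\section{The Small Frequency Case}

This section proves Lemma \ref{small}. Suppose first that one of the two frequencies is much smaller than $\lambda$, say $|a_1| \le c_0\lambda$. Then $\Lambda = |a_1|$. Write $\z_1 = Z(P,Q)$, and set
\[
\z_1(z) = Z(P - z\overline Q,\ Q + z\overline P), \qquad \z_2'(z) = \z_2' + \z_1' - \z_1'(z), \qquad |z| \le 1.
\]
Then
\[
|a_1(z)| = \Lambda(1+|z|^2).
\]
We have $|\z_2| = O(\lambda)$ and $|\z_2\cdot e_3| \ge (1-c_0)\lambda$, while
\[
-\z_2'(z)\cdot\z_2'(z) = (\z_2\cdot e_3)^2 + O(\lambda\Lambda).
\]
For small $c_0$, this function has a holomorphic square root which equals $\z_2\cdot e_3$ at $z=0$. Use it as the third component of $\z_2(z)$. This defines a disc with $\z_j(z) = \z_j + O(\Lambda)$. On $|z|\le\frac12$ we get $\dot\z_j = O(\Lambda)$, so $E = O(1)$, and \eqref{stay} holds.

The vector $a_2(z)$ is harmonic, has length comparable to $\lambda$, and has gradient $O(\Lambda)$. Hence $\Delta|a_2| = O(\Lambda^2/\lambda)$. Regard
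\[
\rho = |a_1| + |a_2| + \frac{(|a_1|-|a_2|)^2}{\lambda}
\]
as a function of $|a_1|$, $|a_2|$ and $\lambda$. Its derivative in $|a_1|$ is $-1+O(c_0)$, its other first derivatives are $O(1)$, and its second derivatives are $O(1/\lambda)$. So $\Delta\rho = \Lambda(-4+O(c_0))$. Fix $c_0$ so small that
\[
-5\Lambda \le \Delta\rho \le -3\Lambda \quad\text{and}\quad s \le 3 \qquad\text{for } |z|\le\tfrac12.
\]
Now $g'<0<g''$ and $\nabla s = O(\Lambda/\lambda)$. By \eqref{lap1}, $\Delta(\lambda g(s))$ lies between two positive multiples of $\Lambda$, which depend only on $K$ and $\gamma$. The expression \eqref{lap3} is $O((\e + 1/\lambda)\Lambda)$. Thus \eqref{test} holds for any $K$ and $\gamma$, once $\e_0$ is small and $R_0$ is large.

It remains to treat pairs with $|a_1|,|a_2| \ge c_0\lambda$. For these, $\Lambda$, $\lambda$, $|a_j|$ and $\tau$ are all comparable. Put $D = \cos\alpha_2/\cosh\beta_1$. By \eqref{srho},
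\begin{gather*}
\partial_{\alpha_1}s = \frac{\sinh\alpha_1}{\cos\beta_2}, \qquad
\partial_{\beta_2}s = \frac{\cosh\alpha_1\sin\beta_2}{\cos^2\beta_2},\\
\partial_{\alpha_2}s = -\frac{2D\sin\alpha_2}{\cosh\beta_1}, \qquad
\partial_{\beta_1}s = -2D^2\tanh\beta_1 .
\end{gather*}
These derivatives, and also $s$ and $|a_j|/\lambda$, are continuous functions of
\[
(\alpha_1,\ \alpha_2 \bmod 2\pi,\ \tanh\beta_1,\ \beta_2),
\]
even when $\tanh\beta_1$ is allowed to equal $\pm1$. The conditions $1.01\le s\le s_0$ and $|a_j|\ge c_0\lambda$ define a compact set of these parameters. The four derivatives vanish together only if $\alpha_1=\beta_2=0$ and $D \in\{0,1,-1\}$. In that case either $s=1$ or one of the $a_j$ is zero, and both possibilities are excluded. So the gradient of $s$ is bounded below on the compact set.

Move whichever of $\alpha$ and $\beta$ has the larger gradient, by adding $z$ to it. If $R_0$ is large, then on $|z|\le\Lambda^{-3/4}$ we have \eqref{stay}, and
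\[
c_1 \le |\nabla\log s| \le C_1, \qquad |\Delta\rho|/\rho \le C_1, \qquad s \le 2s_0, \qquad E \le C_1,
\]
where $c_1,C_1>0$ depend only on $s_0$. Choose $K \geq 1$ with $(1+K)c_1^2 \ge C_1+1$. Then \eqref{lap2} gives
\[
\Delta(\lambda s^{-K}) \ge \lambda(2s_0)^{-K}.
\]
The term $\Delta(\lambda s^{-1/4})$ is $O(\lambda)$, so for small $\gamma$ the function $\Delta(\lambda g(s))$ lies between two positive multiples of $\lambda$. Finally, \eqref{lap3} is $O(\e\lambda+1)$. Decreasing $\e_0$ and increasing $R_0$ gives \eqref{test}, and Lemma \ref{small} is proved.

\section{The Large Frequency Case}

This section proves Lemma \ref{large}. If $s_0$ is large, then $\Lambda = \lambda$ and both $|a_j|$ are comparable to $\tau$. I will show that, for an absolute choice of $s_0$ and for large $R_0$, there is a disc $|z|\le\lambda^{-3/4}$ on which $\dot\z_j = O(\tau)$, $|\nabla\log\lambda| + |\nabla\log\rho| = O(1)$, and
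\begin{gather}
\frac54|\nabla\log s|^2 - \frac{\Delta\rho}{\rho} \ge \frac18, \label{L1}\\
|\Delta\log\rho| + |\nabla\log\lambda|\,|\nabla\log\rho| + E = O(s^{-1/2}). \label{L2}
\end{gather}
This is enough. The first two bounds give \eqref{stay}, and show that $\lambda$ and $s$ stay comparable to their values at the centre. By \eqref{lap2} and \eqref{L1}, $\Delta(\lambda s^{-K}) \ge 0$ and $\Delta(\lambda s^{-1/4}) \ge \lambda s^{-1/4}/32$, and both are $O_K(\lambda)$. By \eqref{L2}, the expression \eqref{lap3} is $O((\e\lambda+1)s^{-1/2})$. So \eqref{test} holds when $\e_0$ is small and $R_0$ is large.

We have $\cosh\alpha_1/\cos\beta_2 \ge s-1$. Thus either $\cosh\alpha_1 \ge (s-1)^{1/2}$, or $\cos\beta_2 \le (s-1)^{-1/2}$.

In the first case, replace $\alpha$ with $\alpha+z$. Then $\z_1+\z_2$ and $\lambda$ are constant on the disc. By \eqref{srho},
\[
\log\rho = |\alpha_1| + \text{constant} + O(e^{-|\alpha_1|}),
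\]
and the remainder obeys the same bound after one or two differentiations. Therefore
\[
|\nabla\log s| = 1 + O(s^{-1/2}), \qquad \Delta\log\rho = O(s^{-1/2}), \qquad \frac{\Delta\rho}{\rho} = 1 + O(s^{-1/2}).
\]
This gives \eqref{L1} for large $s_0$. If $c = \pm1$ is the sign of $\alpha_1$, then \eqref{coords} shows that $\dot\z_j - c\z_j = O(b\cosh\beta_1)$. Hence
\[
E \le C\,\frac{1 + b\cosh\beta_1}{\tau} = C\Big(\frac1\tau + \frac1{\cosh\alpha_1}\Big) = O(s^{-1/2}),
\]
which completes \eqref{L2}.

In the second case, let $c_* = O(s^{-1/2})$ be the value of $\cos\beta_2$ at the given pair, and replace $\beta$ with $\beta+c_*z$. On the disc, $\cos\beta_2 = c_*(1+O(|z|))$. So for large $s_0$ and $R_0$,
\[
|\nabla\log\lambda|^2 = c_*^2\big(\tanh^2\beta_1 + \tan^2\beta_2\big) \in \big[\tfrac12,2\big].
\]
The derivative bounds at the end of section 3 give
\[
\nabla\log\rho = O(c_*), \qquad |\Delta\log\rho| + \frac{|\Delta\rho|}{\rho} = O(c_*^2), \qquad E = O(c_*).
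\]
Since $\log s = \log\rho - \log\lambda$, both \eqref{L1} and \eqref{L2} follow. This proves Lemma \ref{large}, and with it Theorem \ref{PL}.

\section{Complex Geometric Optics Solutions}

We first represent flows by potentials which solve a system with principal part $\Delta$. Representations of this kind appear in [ER] and [HLW].

\begin{lemma}\label{potentials}
Suppose a vector field $w$ and a function $f$ satisfy
\begin{equation}\label{system}
\begin{split}
\mu\Delta w &= \nabla\mu\times\curl w - (\dv w)\nabla\mu + 2(\nabla^2\mu)(w+\nabla f),\\
\Delta f &= -\dv w.
\end{split}
\end{equation}
Then $u = w+\nabla f$ and $p = 2\nabla\mu\cdot u - \mu\dv w$ satisfy $\St_\mu(u,p)=0$.
\end{lemma}

\begin{proof}
For any divergence free $u$, and with $q = 2\nabla\mu\cdot u - p$, the product rule gives
\begin{equation}\label{curlform}
\dv\sigma_\mu(u,p) = \nabla q - \curl(\mu\curl u) - 2(\nabla^2\mu)u.
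\end{equation}
Our $u$ is divergence free by the second equation of \eqref{system}. Also $q = \mu\dv w$ and $\curl u = \curl w$. Since
\[
\curl(\mu\curl w) = -\mu\Delta w + \nabla(\mu\dv w) - (\dv w)\nabla\mu + \nabla\mu\times\curl w,
\]
the first equation of \eqref{system} says that \eqref{curlform} vanishes.
\end{proof}

Formula \eqref{curlform} also gives the unique continuation which we need. If $\St_\mu(u,p)=0$, then \eqref{curlform} and its divergence express $\Delta u$ and $\Delta q$ linearly in terms of $u$, $\nabla u$ and $\nabla q$. By Aronszajn's theorem [Ar], a solution on a connected open set is zero if it vanishes on a nonempty open subset. The same is true if $u$ and $\sigma_\mu(u,p)\nu$ vanish on an open piece of a smooth boundary. Indeed, the extension by zero is then a weak solution across that piece, for any smooth extension of $\mu$.

Now let $\mu$ be smooth and positive near a point $x_*$. For small $r>0$, let $B_r$ be the open ball of radius $r$ centred at $x_0 = x_* - re_3$, and introduce the inversion
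\[
y = r\,\frac{x-x_0}{|x-x_0|^2}.
\]
It sends $x_*$ to $e_3$, and $B_r \setminus \{x_0\}$ to $\{|y|>1\}$. Let $\K$ be the shell $\{\frac1{10}\le|y|\le2\}$. For the rest of this section, constants written $C$ are independent of $r$, while constants written $C_r$ may depend on it.

For any function $V$ we have $\Delta_x(|y|V) = r^{-2}|y|^5\Delta_yV$. So if $(w,f) = |y|V$, then \eqref{system} becomes
\begin{equation}\label{inverted}
\Delta_yV = \A V,
\end{equation}
where $\A$ is a first order $4\times4$ differential operator. On $\{\frac1{20}\le|y|\le3\}$, its coefficients are $O(r)$, together with their derivatives of each order. Multiply $\A$ by a fixed cutoff which equals one on $\K$ and is supported in $\{\frac1{20}<|y|<3\}$. Then \eqref{inverted} makes sense on all of $\R^3$.

For real $a \ne 0$, let $\Sigma_a$ be the circle of null vectors with real part $a$, and let $d\ell$ be arc length on it.

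\begin{prop}\label{CGO}
Let $r$ be small. For $\z\in\N$ there is a smooth $4\times4$ matrix solution $\Psi_\z = e^{\z\cdot y}m_\z$ of \eqref{inverted}, with
\[
\|m_\z - I\|_{H^{20}(|y|<4)} \le Cr.
\]
It is a $C^1$ function of $\z$ with values in $H^{20}(|y|<4)$. If $\z(z)\in\N$ is holomorphic in $z$ and $a = \re\z$, then
\begin{equation}\label{dbar}
\dbar\Psi_{\z} = \int_{\Sigma_a}\Psi_\kappa\,T(\kappa)\,d\ell(\kappa), \qquad
\int_{\Sigma_a}|T|\,d\ell \le C\inf_{c\in\C}\frac{|c|+|\dot\z-c\z|}{|\z|},
\end{equation}
for some matrices $T(\kappa)$ which do not depend on $y$.
\end{prop}

\begin{proof}
Let $G_\z$ be the Fourier multiplier with symbol $((\z+i\xi)\cdot(\z+i\xi))^{-1}$. The estimate of Sylvester and Uhlmann [SU] implies that $\|G_\z\phi\|_{L^2(|y|<5)} \le C|\z|^{-1}\|\phi\|_{L^2}$ for $\phi$ supported in $|y|\le3$. Caccioppoli's inequality then bounds $\nabla G_\z\phi$. Since $G_\z$ commutes with derivatives,
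\[
|\z|\,\|G_\z\phi\|_{H^{20}(|y|<4)} + \|\nabla G_\z\phi\|_{H^{20}(|y|<4)} \le C\|\phi\|_{H^{20}}.
\]
Put $\A_\z = e^{-\z\cdot y}\A e^{\z\cdot y}$. On $H^{20}$ functions supported in $|y|\le3$, the operator $\A_\z G_\z$ has norm at most $Cr \le \frac12$. So we can solve $\phi_\z = \A_\z I + \A_\z G_\z\phi_\z$, with $\|\phi_\z\|_{H^{20}} \le Cr|\z|$. Then $m_\z = I + G_\z\phi_\z$ gives the required solution, which is smooth by elliptic regularity.

The operator $e^{\z\cdot y}G_\z e^{-\z\cdot y}$ is convolution with Faddeev's fundamental solution [Fa],
\[
g_a(y) = (2\pi)^{-3}\int\frac{e^{\kappa\cdot y}}{\kappa\cdot\kappa}\,d\xi, \qquad \kappa = a+i\xi,
\]
which depends only on $a$. Since $I - \A(g_a*\cdot)$ is invertible, so is $I - g_a*\A$ on $H^{21}(|y|<4)$, and
\begin{equation}\label{LS}
\Psi_\kappa = (I - g_a*\A)^{-1}\big(e^{\kappa\cdot y}I\big) \qquad\text{for every } \kappa\in\Sigma_a .
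\end{equation}

To differentiate $g_a$, pair it with a test function and write $\nabla_a = 2\nabla_{\bar\kappa} - i\nabla_\xi$. The $\xi$ derivative integrates to zero. Also $\nabla_{\bar\kappa}(\kappa\cdot\kappa)^{-1} = 2\pi\bar\kappa\,\delta(\kappa\cdot\kappa)$, and $\delta(\kappa\cdot\kappa)\,d\xi = (4|a|^2)^{-1}d\ell$. This gives the classical formula
\[
\nabla_ag_a(y) = \frac1{8\pi^2|a|^2}\int_{\Sigma_a}\bar\kappa\,e^{\kappa\cdot y}\,d\ell(\kappa).
\]
The right side is smooth in $(a,y)$. By \eqref{LS}, $\Psi_\z$ is therefore $C^1$ in $\z$. Now differentiate \eqref{LS}, using $\dbar a = \frac12\overline{\dot\z}$ and the holomorphy of $e^{\z\cdot y}$. We obtain the identity in \eqref{dbar}, with
\[
T(\kappa) = \frac{\overline{\dot\z\cdot\kappa}}{16\pi^2|a|^2}\int e^{(\z-\kappa)\cdot y}\phi_\z(y)\,dy .
\]
The vector $\z-\kappa$ is imaginary, so the integral is at most $C|\z|\langle\kappa-\z\rangle^{-20}$. Moreover, $\dot\z\cdot\z=0$ and $|\z\cdot\kappa| = \frac12|\kappa-\z|^2$. Hence for any $c$,
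\[
|\dot\z\cdot\kappa| \le \tfrac12|c|\,|\kappa-\z|^2 + |\dot\z-c\z|\,|\kappa-\z|.
\]
Integrating over $\Sigma_a$ gives the bound in \eqref{dbar}.
\end{proof}

By Lemma \ref{potentials}, the $l$th column of $|y|\Psi_\z$ gives a solution $(u^l_\z,p^l_\z)$ of the Stokes system on $\K$, for $l=1,\dots,4$. These solutions inherit \eqref{dbar}, and on $\K$ they satisfy
\begin{equation}\label{size}
|\nabla^nu^l_\z| + |\nabla^np^l_\z| \le C_r|\z|^{n+1}e^{a\cdot y}, \qquad n = 0,1,2.
\end{equation}
In the end we will use only the fourth column. The others are needed because \eqref{dbar} mixes the columns.

\begin{lemma}\label{product}
For $j=1,2$, let $u_j$ be the solution $u^4_{\z_j}$ for a viscosity $\mu_j$. Put $k=\z_1+\z_2$, and suppose that $|\z_1|,|\z_2| \le |k|$. Then on $\K$,
\[
\Def u_1:\Def u_2 = \frac{|y|^{10}}{4r^4}\,e^{k\cdot y}\Big((k\cdot k)^2(1+q_0) + (k\cdot k)|k|\,q_1 + |k|^2q_2\Big),
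\]
where $\|q_0\|_{H^{18}(\K)} \le Cr$ and $\|q_1\|_{H^{18}(\K)} + \|q_2\|_{H^{18}(\K)} \le C_r$.
\end{lemma}

\begin{proof}
Let $\Phi_j = \z_j\cdot y$ and $\theta_j = \nabla_x\Phi_j$. The inversion is conformal, so
\[
\theta_j\cdot\theta_j = 0, \qquad \theta_1\cdot\theta_2 = r^{-2}|y|^4\,\z_1\cdot\z_2 = \tfrac12r^{-2}|y|^4\,k\cdot k .
\]
Direct differentiation gives
\[
\nabla_x^2\Phi_j = -2|x-x_0|^{-2}\big(\theta_j\otimes(x-x_0) + (x-x_0)\otimes\theta_j + \Phi_jI\big).
\]
Let $m_j$ be the $(4,4)$ entry of $m_{\z_j}$. Since $\Def u = \Def w + \nabla^2f$, it follows that
\[
e^{-\Phi_j}\Def u_j = |y|\,m_j\,\theta_j\otimes\theta_j + (\theta_j\otimes X_j + X_j\otimes\theta_j) + \Phi_jY_jI + Z_j .
\]
Here the vector $X_j$, the scalar $Y_j$ and the matrix $Z_j$ are bounded by $C_r$ in $H^{18}(\K)$.

Contract the two expressions. The two leading terms give $|y|^2m_1m_2(\theta_1\cdot\theta_2)^2$, and $q_0 = m_1m_2-1$ is $O(r)$. A leading term paired with the second term of the other expression gives $\theta_1\cdot\theta_2$ times a factor of size $|k|$. A leading term paired with the identity matrix gives zero. Every other product has size at most $|k|^2$.
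\end{proof}

\section{Solutions Vanishing on the Inaccessible Boundary}

From now on, assume the hypotheses of Theorem \ref{main2}. They continue to hold if $B_0$ is replaced by a smaller open set which meets $\Gamma$. By linearity they also hold for complex valued solutions. Fix $g_0\in C_0^\infty(\Gamma)$ with $\int g_0\cdot\nu=1$.

Let $W$ be either the empty set, or a connected open subset of $\Om_1\cap\Om_2$ which contains $B_0\cap\Om_1$ and on which $\mu_1=\mu_2$.

\begin{lemma}\label{transfer}
Let $(u,p)$ be smooth on $\overline{\Om_1}$. Suppose that $u|_{\partial\Om_1}\in C_0^\infty(\Gamma)$, and that the source $\St_{\mu_1}(u,p)$ has compact support in $W$. Then there is a smooth pair $(u^\sharp,p^\sharp)$ on $\overline{\Om_2}$, with the same source for $\St_{\mu_2}$ and the same boundary value, such that
\[
\sigma_{\mu_2}(u^\sharp,p^\sharp)\nu = \sigma_{\mu_1}(u,p)\nu \ \text{ on } \Gamma, \qquad (u^\sharp,p^\sharp) = (u,p) \ \text{ in } W.
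\]
For boundary values supported in a fixed compact subset of $\Gamma$, the $H^2\times H^1$ norm of $(u^\sharp,p^\sharp)$ is at most a constant times that of $(u,p)$.
\end{lemma}

\begin{proof}
If the source is zero, the equality of the tractions is our hypothesis, and equality in $W$ follows by unique continuation.

In general, let $(f,f_0)$ be the source, and solve for $(u^\sharp,p^\sharp)$ in $\Om_2$. The compatibility condition is the same in both domains. Take any $g\in C_0^\infty(\Gamma)$ with $\int g\cdot\nu=0$. By the first case, there are solutions $(v_j,\pi_j)$ in $\Om_j$ with no source and with boundary value $g$, which agree in $W$ and have the same traction on $\Gamma$. Green's formula gives
\[
\int_\Gamma\sigma_{\mu_1}(u,p)\nu\cdot g = \int_\Gamma\sigma_{\mu_1}(v_1,\pi_1)\nu\cdot u + \int_W(f\cdot v_1 + f_0\pi_1).
\]
The corresponding formula in $\Om_2$ has the same right side. So the tractions of $(u,p)$ and $(u^\sharp,p^\sharp)$ differ on $\Gamma$ by a constant multiple of $\nu$. We remove this difference by adding a constant to $p^\sharp$. Unique continuation then gives equality in $W$.

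The bound follows from \eqref{forward}. The added constant is controlled by pairing the tractions with $g_0$ and using the trace theorem.
\end{proof}

We now work near a point $x_*$, in one of two situations. In each, the axes are rotated so that the balls $B_r$ of section 6 lie as described for all small $r$.
\begin{enumerate}
\item[(A)] $W$ is empty, $x_*\in\Gamma$, and $B_r$ lies outside $\Om_1$.
\item[(B)] $x_*\in\Om_1\cap\Om_2$, and $B_r\subset W$.
\end{enumerate}
In both cases the two domains agree near $x_*$, and I will call them both $\Om$ there. In case (A), extend $\mu_1$ and $\mu_2$ smoothly past $x_*$. The two extensions need not be equal. Take $r$ so small that the ball $\{|y|\ge\frac1{20}\}$ lies in this neighbourhood of $x_*$, and meets the boundaries only in $\Gamma$.

Let $\eta$ equal $\mu_1-\mu_2$ in $\Om$ and zero outside $\Om$. Then $\eta=0$ for $|y|>1$. Let $\chi$ be a smooth function of $|y|$ which is zero for $|y|\le\frac18$ and one for $|y|\ge\frac14$. Define
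\[
\B(u_1,u_2) = \int 2\chi\eta\,\Def u_1:\Def u_2\,dx .
\]
For $(\z_1,\z_2)\in\M$, let $F(\z_1,\z_2)$ be the $4\times4$ matrix with entries
\[
F_{lm} = e^{-(\z_1+\z_2)\cdot e_3}\,\B\big(u^l_{\z_1},u^m_{\z_2}\big),
\]
where the first solution belongs to $\mu_1$ and the second to $\mu_2$.

\begin{prop}\label{decay}
For each small $r$, the function $F$ satisfies the hypotheses of Theorem \ref{PL}.
\end{prop}

\begin{proof}
Constants in this proof may depend on $r$. On the support of $\eta$ we have $y_3\le1$, so (i) follows from \eqref{size}. The exponential factor in $F$ is holomorphic, and its modulus $e^{-\lambda}$ depends only on the real parts. So (iii) follows from \eqref{dbar}.

To prove (ii), write $(u_1,p_1)$ and $(u_2,p_2)$ for the two solutions in an entry of $F$. Let $\chi_1$ be a smooth function of $|y|$ which is one for $|y|\le\frac98$ and zero for $|y|\ge\frac54$. In $\Om_1$,
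\[
\St_{\mu_1}(\chi\chi_1u_1,\chi\chi_1p_1) = S_{\rm near} + S_{\rm far}.
\]
Here $S_{\rm near}$ is supported where $\frac98\le|y|\le\frac54$, so it has compact support in $W$. In case (A) it is zero. The term $S_{\rm far}$ is supported where $\frac18\le|y|\le\frac14$.

Solve $\St_{\mu_1}(v,\pi) = S_{\rm far}$ in $\Om_1$, with $\pi$ of mean zero and with boundary value $cg_0$, where $c$ is the integral of the scalar component of $S_{\rm far}$. Then
\[
(\tilde u,\tilde p) = \chi\chi_1(u_1,p_1) - (v,\pi)
\]
has its source in $W$, and $\tilde u$ vanishes on $\partial\Om_1\setminus\Gamma$. By \eqref{forward} and \eqref{size},
\[
\|(v,\pi)\|_{H^2\times H^1} \le C\tau^3e^{|a_1|/4}, \qquad
\|(\tilde u,\tilde p)\|_{H^2\times H^1} \le C\tau^3e^{5|a_1|/4}.
\]
For $|y|\le1$ we have $u_1-\tilde u = (1-\chi)u_1+v$, and therefore
\begin{equation}\label{B1}
|\B(u_1-\tilde u,u_2)| \le C\tau^5e^{|a_1|/4+|a_2|}.
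\end{equation}

Apply Lemma \ref{transfer} to $(\tilde u,\tilde p)$. Near $x_*$, put
\[
U = \tilde u-u^\sharp, \qquad \Theta = \sigma_{\mu_1}(\tilde u,\tilde p) - \sigma_{\mu_2}(u^\sharp,p^\sharp).
\]
Both are divergence free in $\Om$, and both vanish in $B_r\cap\Om$. On $\Gamma$ we have $U=0$ and $\Theta\nu=0$. Integration by parts gives
\[
\int_\Om\Theta:\nabla(\chi u_2)\,dx = 0, \qquad \int_\Om\sigma_{\mu_2}(u_2,p_2):\nabla(\chi U)\,dx = 0.
\]
When we subtract these, the terms in which $\chi$ is not differentiated combine to give $\B(\tilde u,u_2)$. Thus
\[
\B(\tilde u,u_2) = \int_\Om\big(\sigma_{\mu_2}(u_2,p_2)U - \Theta u_2\big)\cdot\nabla\chi\,dx .
\]
Since $|y|\le\frac14$ on the support of $\nabla\chi$,
\begin{equation}\label{B2}
|\B(\tilde u,u_2)| \le C\tau^5e^{5|a_1|/4+|a_2|/4}.
\end{equation}
If $|a_1|,|a_2|\le\frac35\lambda$, both exponents in \eqref{B1} and \eqref{B2} are at most $\frac9{10}\lambda$. Hence $|F| \le C\lambda^5e^{-\lambda/10}$, which implies (ii).
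\end{proof}

\section{Proof of Theorem \ref{main2}}

\begin{prop}\label{local}
In either of the situations {\rm (A)} and {\rm (B)}, $\mu_1=\mu_2$ in $\Om$ near $x_*$.
\end{prop}

\begin{proof}
As in section 6, $C$ is independent of $r$. Given $k=\lambda e_3+i\xi$, choose a real unit vector $e$ orthogonal to $e_3$ and $\xi$, and set
\[
\z_{1,2} = \tfrac12\big(k \pm i\sqrt{k\cdot k}\;e\big).
\]
These are null vectors with sum $k$, and $|\z_j|^2 = \frac14(|k|^2+|k\cdot k|)$. So $\lambda/3 \le |a_j| \le |k|/2$. For all large $\lambda$ and all $\xi \in \R^3$, Theorem \ref{PL} and Proposition \ref{decay} give
\begin{equation}\label{Bsmall}
\big|\B(u^4_{\z_1},u^4_{\z_2})\big| \le C_r|k|^5e^{(1-1/40)\lambda}.
\end{equation}
Put $h = (2r)^{-1}|y|^4\chi\eta$. This is a bounded function of $y$, supported in $\frac18\le|y|\le1$. Since $dx = r^3|y|^{-6}dy$, Lemma \ref{product} gives
\[
\B(u^4_{\z_1},u^4_{\z_2}) = \int e^{k\cdot y}h\,\Big((k\cdot k)^2(1+q_0) + (k\cdot k)|k|\,q_1 + |k|^2q_2\Big)dy .
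\]

Let $0<d\le\frac1{40}$, and let $h_0$ be the restriction of $h$ to the slab $1-d\le y_3\le1$. The contribution of $h-h_0$ to the last integral is at most $C_r|k|^4e^{(1-d)\lambda}$.

The functions $q_j$ depend on $k$, but we need no regularity in $k$. Given $q\in H^{18}(\K)$, multiply it by a fixed cutoff which is supported in the interior of $\K$ and equals one on $\frac18\le|y|\le1$. Expanding the product in a Fourier series on $(-\pi,\pi)^3$ gives
\[
\Big|\int e^{k\cdot y}h_0\,q\,dy\Big| \le C\|q\|_{H^{18}(\K)}\sum_{n\in\mathbb Z^3}\langle n\rangle^{-18}|\hat h_0(k+in)|.
\]
Apply this to $q_0$, $q_1$ and $q_2$, and use Young's inequality on $|k\cdot k|\,|k|$. Together with \eqref{Bsmall}, we get
\begin{multline}\label{pointwise}
|k\cdot k|^2|\hat h_0(k)| \le C_r|k|^5e^{(1-d)\lambda}\\
+ \big(Cr|k\cdot k|^2 + C_r|k|^2\big)\sum_{n\in\mathbb Z^3}\langle n\rangle^{-18}|\hat h_0(k+in)|.
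\end{multline}
If $k_n = k+in$, then since $\lambda\ge1$,
\[
|k|^{\pm1} \le C\langle n\rangle|k_n|^{\pm1}, \qquad |k\cdot k| \le |k_n\cdot k_n| + C\langle n\rangle^2|k_n|.
\]
Multiply \eqref{pointwise} by $|k|^{-7}$ and take the $L^2$ norm in $\xi$. In the $n$th term, replacing $k$ by $k_n$ costs at most $\langle n\rangle^{11}$, so the series converges. Also $|k|^{-2}$ has bounded $L^2$ norm. The result is
\begin{equation}\label{ineq}
\|\Delta^2h_0\|_{\lambda,-7} \le C_re^{(1-d)\lambda} + Cr\|\Delta^2h_0\|_{\lambda,-7} + C_r\|h_0\|_{\lambda,-5}.
\end{equation}
All of these norms are finite because $h_0\in L^2$, and the constants do not depend on $d$.

Now fix $r$ so small that $Cr\le\frac14$ in \eqref{ineq}. Both $h_0$ and $\Delta h_0$ are supported in the slab. Therefore Theorem \ref{Carl}, applied twice, gives
\[
\|h_0\|_{\lambda,-5} \le Cd\,\|\Delta h_0\|_{\lambda,-6} \le Cd^2\|\Delta^2h_0\|_{\lambda,-7}
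\]
for $\lambda\ge1/d$. Fix $d$ so small that the last term in \eqref{ineq} is at most a quarter of the left side. Then for all large $\lambda$,
\[
\|h_0\|_{\lambda,-5} \le C_re^{(1-d)\lambda}.
\]
If $\varphi$ is a test function supported in $y_3>1-d/2$, then Plancherel's theorem, applied to $e^{\lambda y_3}h_0$ and $e^{-\lambda y_3}\varphi$, gives
\[
\Big|\int h_0\varphi\,dy\Big| \le C_\varphi\lambda^5e^{-(1-d/2)\lambda}\|h_0\|_{\lambda,-5} \longrightarrow 0 \qquad\text{as } \lambda\to\infty.
\]
So $h=0$ for $y_3>1-d/2$. This set is a neighbourhood of $e_3$, and hence $\eta=0$ near $x_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Apply Proposition \ref{local} in situation (A), at any point of $\Gamma$. We can then shrink $B_0$ to a ball such that $B_0\cap\Om_1$ is connected and $\mu_1=\mu_2$ on it.

Let $G$ be the component of $\Om_1\cap\Om_2$ which contains $B_0\cap\Om_1$. Let $W$ be the component of the interior of $\{x\in G:\mu_1(x)=\mu_2(x)\}$ which contains $B_0\cap\Om_1$. Suppose $W\ne G$. Then $W$ has a boundary point in $G$. Choose a point of $W$ very close to it, and take the largest open ball in $W$ with that centre. This ball touches $\partial W$ at a point $x_*\in G$, and we are in situation (B). By Proposition \ref{local}, $\mu_1=\mu_2$ near $x_*$. So $x_*\in W$, which is a contradiction. Therefore $\mu_1=\mu_2$ on $G$. If $\Om_1=\Om_2$ there is nothing more to do, so Theorem \ref{main} is proved.

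The domains are identified by the usual obstacle argument, as in [ACFKO]. Choose a real nonzero $g\in C_0^\infty(\Gamma)$ with $\int g\cdot\nu=0$, and let $(u_j,p_j)$ be a solution in $\Om_j$ with boundary value $g$. By Lemma \ref{transfer}, $u_1=u_2$ in $G$.

Suppose $O=\Om_1\setminus\overline G$ is nonempty. Each point of $\partial O$ lies either in $\partial\Om_1\setminus\Gamma$, or in $\partial G\cap(\partial\Om_2\setminus\Gamma)$. In both cases $u_1$ vanishes there, so $u_1\in H^1_0(O)$. Testing the equation against $u_1$ gives
\[
\int_O\mu_1|\Def u_1|^2\,dx = 0.
\]
By Korn's inequality $u_1=0$ in $O$, and then $p_1$ is locally constant there. Unique continuation forces $u_1=0$ in $\Om_1$, which contradicts $g\ne0$.

Hence $\Om_1\subset\overline G\subset\overline{\Om_2}$. Since $\Om_2$ has smooth boundary, this implies $\Om_1\subset\Om_2$. By symmetry, $\Om_1=\Om_2=G$.
\end{proof}

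\begin{proof}[Proof of Corollary \ref{NS}]
Fix a real $g\in C_0^\infty(\Gamma)$ with $\int g\cdot\nu=0$. Let $(u_j,p_j)$ be the Stokes solution in $\Om_j$ with boundary value $g$ and pressure of mean zero. For small $t$, \eqref{forward} and the contraction principle give a Navier--Stokes solution with boundary value $tg$, which is smooth and satisfies
\[
(u_j^t,p_j^t) = t(u_j,p_j) + O(t^2) \qquad\text{in } H^2\times H^1.
\]
If $u_j^t+v$ is another solution with the same boundary value, then testing against $v$ gives
\[
\int2\mu_j|\Def v|^2\,dx = -\int\big((v\cdot\nabla)u_j^t\big)\cdot v\,dx \le C|t|\,\|v\|_{H^1}^2 .
\]
So $v=0$ for small $t$. The hypothesis therefore implies that the tractions of $(u_1^t,p_1^t)$ and $(u_2^t,p_2^t)$ agree on $\Gamma$, up to a constant multiple of $\nu$. Dividing by $t$ and letting $t\to0$ shows the same for $(u_1,p_1)$ and $(u_2,p_2)$. Thus the Stokes Cauchy data agree, and Theorem \ref{main2} applies.
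\end{proof}

\section{References}

\begin{enumerate}

\item[{[ADN]}] Agmon, S., Douglis, A., and Nirenberg, L. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \textit{Comm. Pure Appl. Math.} 17, 35--92 (1964).

\item[{[ACFKO]}] Alvarez, C., Conca, C., Friz, L., Kavian, O., and Ortega, J.H. Identification of immersed obstacles via boundary measurements. \textit{Inverse Problems} 21, 1531--1552 (2005).

\item[{[Ar]}] Aronszajn, N. A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. \textit{J. Math. Pures Appl.} 36, 235--249 (1957).

\item[{[BC]}] Beals, R., and Coifman, R.R. Multidimensional inverse scatterings and nonlinear partial differential equations. \textit{Proc. Sympos. Pure Math.} 43, 45--70 (1985).

\item[{[Ch]}] Chung, F.J. A partial data result for the magnetic Schr\"odinger inverse problem. \textit{Anal. PDE} 7, 117--157 (2014); arXiv:1111.6658.

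\item[{[COST]}] Chung, F.J., Ola, P., Salo, M., and Tzou, L. Partial data inverse problems for Maxwell equations via Carleman estimates. arXiv:1502.01618.

\item[{[DD]}] Diao, H., and Durdiev, U. Unique determination of the Lam\'e parameters in three dimensions. arXiv:2610.14741.

\item[{[DKSU]}] Dos Santos Ferreira, D., Kenig, C.E., Sj\"ostrand, J., and Uhlmann, G. On the linearized local Calder\'on problem. \textit{Math. Res. Lett.} 16, 955--970 (2009).

\item[{[ER]}] Eskin, G., and Ralston, J. On the inverse boundary value problem for linear isotropic elasticity. \textit{Inverse Problems} 18, 907--921 (2002).

\item[{[Fa]}] Faddeev, L.D. Growing solutions of the Schr\"odinger equation. \textit{Dokl. Akad. Nauk SSSR} 165, 514--517 (1965).

\item[{[HLW]}] Heck, H., Li, X., and Wang, J.-N. Identification of viscosity in an incompressible fluid. \textit{Indiana Univ. Math. J.} 56, 2489--2510 (2007).

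\item[{[IUY]}] Imanuvilov, O., Uhlmann, G., and Yamamoto, M. On reconstruction of Lam\'e coefficients from partial Cauchy data in three dimensions. arXiv:1205.4436.

\item[{[IY]}] Imanuvilov, O., and Yamamoto, M. Global uniqueness in inverse boundary value problems for Navier--Stokes equations and Lam\'e system in two dimensions. arXiv:1309.1694.

\item[{[JWWY]}] Jia, Y., Wu, C., Wu, H., and Yang, J. Recovering discontinuous viscosity coefficients for inverse Stokes problems by boundary measurements. arXiv:2511.18812.

\item[{[KSU]}] Kenig, C.E., Sj\"ostrand, J., and Uhlmann, G. The Calder\'on problem with partial data. \textit{Ann. of Math.} 165, 567--591 (2007).

\item[{[LUW]}] Lai, R.-Y., Uhlmann, G., and Wang, J.-N. Inverse boundary value problem for the Stokes and the Navier--Stokes equations in the plane. \textit{Arch. Ration. Mech. Anal.} 215, 811--829 (2015).

\item[{[LW]}] Li, X., and Wang, J.-N. Determination of viscosity in the stationary Navier--Stokes equations. \textit{J. Differential Equations} 242, 24--39 (2007).

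\item[{[Li]}] Liu, G. Determining the viscosity from the boundary information for incompressible fluid. arXiv:2006.04310.

\item[{[NA]}] Nachman, A.I., and Ablowitz, M.J. A multidimensional inverse-scattering method. \textit{Stud. Appl. Math.} 71, 243--250 (1984).

\item[{[O1]}] OpenAI. Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch. Preprint, github.com/openai/math (2026).

\item[{[O2]}] OpenAI. Determination of a metric and a unitary connection from one boundary patch. Preprint, github.com/openai/math (2026).

\item[{[O3]}] OpenAI. Global uniqueness for the smooth isotropic elasticity inverse problem. Preprint, github.com/openai/math (2026).

\item[{[SU]}] Sylvester, J., and Uhlmann, G. A global uniqueness theorem for an inverse boundary value problem. \textit{Ann. of Math.} 125, 153--169 (1987).

\item[{[UW]}] Uhlmann, G., and Wang, Y. The partial data Calder\'on problem in dimension three. arXiv:2606.10247.

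\end{enumerate}

\end{document}
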